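# K-moduli of Poisson Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the moduli space of Poisson K-polystable Fano varieties, in every dimension and with no hypothesis on the rank or the symplectic foliation of the Poisson tensor. We prove that Poisson K-semistability, as defined by Apostolov, Pym and Streets, is an open and bounded condition, that the resulting stack has a separated good moduli space, and that it satisfies semistable reduction. Like the moduli space of Higgs bundles, this space has a scaling action with limits at zero and proper fixed locus, and it contains objects whose underlying variety is unstable. We also obtain a valuative criterion for Poisson K-stability, and the reductivity of the automorphism groups of polystable objects. The main new tool is an extension theorem for bivector fields along linear series that need not be finitely generated, which we prove by Monge–Ampère techniques.

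## 1. Introduction

### 1.1. K-moduli of Fano varieties

K-stability was introduced to detect Kähler–Einstein metrics, and it has since become the basis of the moduli theory of Fano varieties. Throughout, a *Fano variety* is a complex projective klt variety with ample anticanonical divisor.

K-stability can be tested on special test configurations [LX], and on valuations [Fu, Li]. K-semistability is bounded [Ji] and open [BLX, Xu]. The stack of K-semistable Fano varieties has a separated good moduli space [BX, ABHX], which is projective [XZ, LXZ].

### 1.2. Poisson K-stability

Apostolov, Pym and Streets [APS] recently extended K-stability to varieties with a Poisson structure $\sigma$. A test configuration is *Poisson* if $\sigma$ extends over its central fibre. The pair $(X,\sigma)$ is *Poisson K-semistable* if every normal Poisson test configuration has Donaldson–Futaki invariant $\mathrm{DF}\geq 0$. It is *Poisson K-polystable* if, moreover, $\mathrm{DF}=0$ only when the central fibre is isomorphic to $(X,\sigma)$. We use this definition for Fano varieties polarized by $-K_X$, with polarized (algebraic) test configurations.

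The authors of [APS] conjecture that this condition governs the existence of generalized Kähler structures of constant scalar curvature. They also expect it to yield moduli spaces by algebro-geometric means [APS, §4]. As evidence, they show that on a fixed K-polystable manifold with reductive automorphism group, it reduces to geometric invariant theory for the bivector.

That argument does not reach K-unstable varieties, which a Poisson structure can stabilize, just as a Higgs field can stabilize a vector bundle. Nor can one simply repeat the classical proofs. They use resolutions of singularities and finitely generated approximations of filtrations, and both operations destroy the Poisson condition.

### 1.3. The moduli theorem

Our main result confirms the expectation of [APS] for all Fano varieties.

**Theorem 1.** *Let $\mathcal M_{n,V}$ be the stack of Poisson K-semistable Fano varieties $(X,\sigma)$ with $\dim X=n$ and $(-K_X)^n=V$.*

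1. *The stack $\mathcal M_{n,V}$ is algebraic of finite type, and is open in the stack of all Poisson Fano varieties.*
2. *It has a separated good moduli space $M_{n,V}$, whose closed points are the isomorphism classes of Poisson K-polystable pairs.*
3. *Consider a family of Poisson Fano varieties over the germ of a smooth curve, with Poisson K-semistable general fibre. After a finite base change, its central fibre can be replaced by a Poisson K-semistable one.*
4. *For the action $\lambda\cdot(X,\sigma)=(X,\lambda\sigma)$ of $\mathbb C^*$ on $M_{n,V}$, every point has a limit as $\lambda\to0$, and the fixed locus is proper.*

The ordinary K-moduli space is the locus $\sigma=0$. The whole space is not proper in general, already for $X=\mathbb P^2$. Parts (3) and (4) take the place of properness, as they do for Higgs bundles [Lan, Si].

**Corollary 1.** *If $(X,\sigma)$ is Poisson K-polystable, then $\operatorname{Aut}(X,\sigma)$ is reductive. Every Poisson K-semistable Fano variety specially degenerates to a unique Poisson K-polystable one.*

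For smooth $X$, reductivity is also predicted by the conjecture of [APS], through the generalized Kähler Matsushima theorem. We do not address the existence of metrics here, nor the quasi-projectivity of $M_{n,V}$.

Two other moduli theories are close to ours. On a surface, a Poisson structure is an anticanonical section, and pairs with an anticanonical boundary have K-moduli spaces [ADL, Zh]. Papazachariou [Pa1, Pa2] has developed K-stability for adjoint foliated structures, including S-completeness and $\Theta$-reductivity. That condition depends on a parameter, and on a foliation rather than a tensor. No foliated minimal model program is used below.

### 1.4. A valuative criterion and boundedness

Call a prime divisor $E$ over $X$ *Poisson* if $\sigma$ is regular and tangent to $E$ at its generic point. Put
$$\delta(X,\sigma)=\inf_{E\text{ Poisson}}\frac{A(E)}{S(E)},\qquad \bar\delta(X,\sigma)=\min\{1,\delta(X,\sigma)\},$$
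where $A$ is the log discrepancy and $S$ is the expected vanishing order.

**Theorem 2.** *For a Poisson Fano variety, the following are equivalent:*

1. *$(X,\sigma)$ is Poisson K-semistable;*
2. *$\mathrm{DF}\geq0$ for every special Poisson test configuration;*
3. *$\delta(X,\sigma)\geq1$.*

*When they hold, every normal Poisson test configuration with $\mathrm{DF}=0$ is special. When they fail, $\delta(X,\sigma)$ is computed by a special Poisson divisor.*

The criterion is usable in practice. Example 4.5 shows that the blow-up of $\mathbb P^3$ at a point, which is K-unstable, carries Poisson K-polystable structures. However, there is a universal limit to the instability that a Poisson structure can repair.

**Theorem 3.** *There is $\epsilon_n>0$ such that $\delta(X)\geq\epsilon_n\,\bar\delta(X,\sigma)$ for every Poisson Fano variety of dimension $n$.*

### 1.5. Outline of the proof

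The filtrations that arise in moduli problems are cut out by vanishing along Poisson divisors. To apply Poisson K-semistability to them, we must show that the valuations computing their log canonical slopes are again Poisson. Theorem 3.1 does this without any finite generation. Its proof bounds $\sigma$ with respect to a sequence of Kähler metrics with Ricci curvature bounded above, outside sets whose measure tends to zero.

With this in hand, we construct complements whose log canonical places are all Poisson. These reduce several questions to the known theory of log Fano pairs, giving Theorem 2 and the valuative criteria for a good moduli space.

Boundedness requires a separate idea. We show that every special log canonical place of a *general* bounded complement is Poisson, using Birkar's theorems on effective birationality and on Fano fibrations. Finally, semistable reduction follows by optimizing the CM degree over a bounded set of models.

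## 2. Poisson valuations and test configurations

We first recall the facts about K-stability that we need. We then introduce the weight of a bivector field along a valuation.

### 2.1. Fano varieties and complements

A *family of Poisson Fano varieties* is a flat projective family $\mathscr X\to T$ of Fano varieties satisfying Kollár's condition, with an $\mathcal O_T$-linear Poisson bracket. The functor $\operatorname{Hom}(\Omega^2_{\mathscr X/T},\mathcal O_{\mathscr X})$ is represented by an affine $T$-scheme, and the Jacobi identity is a closed condition. So the stack of Poisson Fano varieties is affine and of finite type over the stack of Fano varieties. In particular it is algebraic, locally of finite type, and has affine diagonal.

All valuations below are quasi-monomial. A log Fano pair $(X,\Delta)$ is K-semistable if and only if $\delta(X,\Delta)=\inf A_{X,\Delta}/S_{X,\Delta}$ is at least $1$ [Fu, Li, BJ]. A test configuration is *special* if its central fibre is a log Fano pair. A nontrivial one is induced by a multiple of $\operatorname{ord}_E$ for a divisor $E$, also called *special*. We normalize $\mathrm{DF}$ so that the test configuration $\mathscr X_E$ of $\operatorname{ord}_E$ has $\mathrm{DF}=A(E)-S(E)$.

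A *complement* of $X$ is an effective $\Delta\sim_{\mathbb Q}-K_X$ with $(X,\Delta)$ lc. It is an *$N$-complement* if $N(K_X+\Delta)\sim0$. Its *lc places* are the valuations with $A_{X,\Delta}=0$. They form finitely many simplicial cones of monomial valuations on a log resolution. We use [BCHM] freely on varieties of Fano type, together with the following results.

* **(K1)** There is $N=N(n)\geq2$ such that every Fano $n$-fold has an $N$-complement, and every divisorial lc place of a complement is an lc place of an $N$-complement [Bi1], [BLX, §3].
* **(K2)** The function $S$ is continuous on cones of monomial valuations. On the lc places of a family of complements with a fibrewise log resolution, it is independent of the fibre [BLX, §§2, 4].
* **(K3)** If $\delta(X,\Delta)<1$, then it is computed by a special divisor of $(X,\Delta)$ [LXZ, BLZ].
* **(K4)** A normal test configuration of a K-semistable pair with $\mathrm{DF}=0$ is special, and has K-semistable central fibre [LX, LWX].
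* **(K5)** Families of K-semistable pairs satisfy the valuative criteria for S-completeness and $\Theta$-reductivity, for DVRs essentially of finite type [ABHX].

### 2.2. The weight of a bivector field

**Definition 2.1.** The *weight* of a rational bivector field $\sigma$ at a valuation $v$ is
$$w(v)=w_\sigma(v)=\sup_{f,g\neq0}\big(v(f)+v(g)-v(\{f,g\})\big),$$
where $f,g$ are rational functions. We call $v$ *Poisson* if $w(v)\leq0$.

**Lemma 2.2.**

1. *If $v$ is monomial on a log smooth model $(Y,E)$, then $w(v)=-v(\sigma)$, where $\sigma$ is regarded as a rational section of $\wedge^2T_Y(-\log E)$.*
2. *Let $(Y,E)$ be lc with $E$ reduced. If $\sigma$ is regular on $Y$ and tangent to $E$, then $w\leq A_{Y,E}$.*
3. *Let $(\mathscr X,\sigma)$ be a family of Poisson Fano varieties over a smooth curve, and let $P$ be a divisor over a fibre $(X_0,\sigma_0)$. There are valuations $v_\epsilon$ on $\mathscr X$, divisorial for rational $\epsilon$, such that*
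$$A_{\mathscr X,X_0}(v_\epsilon)=\epsilon A_{X_0}(P),\qquad v_\epsilon(\mathfrak a)=\epsilon\operatorname{ord}_P(\mathfrak a|_{X_0}),\qquad w_\sigma(v_\epsilon)\geq\epsilon\, w_{\sigma_0}(P)$$
*for any given ideal $\mathfrak a$ with $\mathfrak a|_{X_0}\neq0$ and all $0<\epsilon\ll1$.*

*Proof.* (1) We have $\{f,g\}/fg=\sigma(d\log f,d\log g)$. Logarithmic vector fields do not decrease $v$, so $d\log f$ has nonnegative order in $\Omega^1_Y(\log E)$. Conversely, this bundle has a local basis of forms $d\log z_i$.

(2) The question is local, and by (1) it suffices to treat a divisor $G$ over $Y$. Passing to the index one cover multiplies both sides by the same ramification index. So we may assume that $K_Y+E$ has a generator $\Omega$.

The reflexive logarithmic form $\sigma\lrcorner\,\Omega$ has at most a logarithmic pole along $G$, by the extension theorem for lc pairs [GKKP, Theorem 1.5]. Its order of vanishing as a logarithmic form is $A_{Y,E}(G)-w(G)$.

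(3) Choose a log resolution on which $P$ is a component of $\widetilde X_0\cap\widetilde P$, and let $v_\epsilon$ have weights $(1,\epsilon)$ on these two divisors. The first equality is adjunction, and the second is immediate.

Let $t$ be a coordinate on the base. The kernel of $d\log t$ in the logarithmic tangent bundle restricts on $\widetilde X_0$ to $T_{\widetilde X_0}(-\log P)$. Since $\sigma$ lies in the exterior square of this kernel, the inequality follows from (1). ∎

By (1), Definition 2.1 agrees with §1.4, and the weight of a divisor is an integer when $\sigma\neq0$. Moreover, $w$ is convex and rational piecewise linear on each cone of lc places. The Poisson valuations in such a cone therefore form a rational polyhedral cone. For related lifting criteria on weighted blow-ups, see [LMPZ].

### 2.3. Test configurations

**Lemma 2.3.** *A normal test configuration is Poisson if and only if the valuations on $X$ induced by the components of its central fibre are Poisson.*

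*Proof.* By normality, $\sigma$ extends if and only if it is regular along each component $E$. The base coordinate $t$ is a Casimir vanishing on $E$, so regularity implies tangency. Finally, $\operatorname{ord}_E$ is the monomial extension to $X\times\mathbb A^1$ of its restriction to $\mathbb C(X)$. The two valuations have the same weight, by Lemma 2.2(1). ∎

Note that a special Poisson test configuration with Poisson K-semistable central fibre has $\mathrm{DF}=0$. Indeed, the action on that fibre and its inverse define Poisson test configurations with opposite invariants.

### 2.4. Complements with Poisson lc places

**Lemma 2.4.** *Let $\Delta$ be an $N$-complement of a Poisson Fano variety, for any $N\geq1$, and let $\Sigma$ be its set of Poisson lc places. There is a $\mathbb Q$-factorial dlt pair $(Y,E)$ birational to $X$, with $E$ reduced and $Y$ of Fano type, such that:*

1. *$M=-(K_Y+E)$ is semiample, and for all $m\geq 0$,*
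$$H^0(Y,mM)=\{s\in H^0(X,-mK_X): v(s)\geq mA(v)\text{ for all }v\in\Sigma\};$$
2. *for $m$ sufficiently divisible and $s$ general in this space, $\frac1m\operatorname{div}_X(s)$ is a complement whose set of lc places is exactly $\Sigma$;*
3. *$Y$ is $\frac1N$-lc.*

*Parts (1) and (2) also hold for a family over the germ of a curve, with a complement containing the central fibre.*

*Proof.* Choose divisors $E_1,\dots,E_r$ generating the cones that make up $\Sigma$. Extract exactly the exceptional ones among them on a $\mathbb Q$-factorial model $Y_0\to X$, which is of Fano type. The divisor $-(K_{Y_0}+\sum E_i)$ is $\mathbb Q$-effective, so it has a minimal model $(Y_1,E')$ on which it is semiample.

The crepant transform of $\Delta$ contains $E'$. Hence $A_{Y_1,E'}\geq A_{X,\Delta}\geq0$. Let $(Y,E)$ be a $\mathbb Q$-factorial dlt modification of $(Y_1,E')$. Then (1) holds, since $v(s)$ is concave and $A$ is linear on each cone.

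Only Poisson divisors have been extracted on $Y_1$. So $\sigma$ is regular there and tangent to $E'$, and Lemma 2.2(2) gives $w\leq A_{Y,E}$. Thus the lc places of $(Y,E)$ lie in $\Sigma$. By Bertini's theorem they are also the lc places of the complement in (2), and these include $\Sigma$ by (1). This proves (2).

Suppose that a divisor $G$ has $A_{Y,E}(G)<1/N$. Then $A_{X,\Delta}(G)=0$, and the integer $w(G)$ is less than $1$. So $G\in\Sigma$. Its centre therefore meets the smooth locus of $Y$, and $A_Y(G)\geq1$. This proves (3). The relative case is identical. ∎

## 3. An extension theorem for bivector fields

This section contains the main estimate. For a big $\mathbb Q$-divisor $D$, we write $\mathbb B_+(D)$ for the augmented base locus, and $\operatorname{ord}_E\|D\|$ for the asymptotic order of vanishing along $E$. The weight of a bivector field twisted by a line bundle is defined using local trivializations.

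**Theorem 3.1.** *Let $Z$ be a smooth projective variety of dimension $d$, let $H$ be a semiample divisor, and let $\sigma\neq0$ be a rational section of $\wedge^2T_Z\otimes\mathcal O(H)$. Let $\Gamma,D$ be $\mathbb Q$-divisors with $K_Z+\Gamma+D\sim_{\mathbb Q}0$. Suppose that:*

* *(a) $D-H$ is big and $\mathbb B_+(D-H)=\mathbb B_+(D)$;*
* *(b) $(Z,\Gamma+D')$ is sub-klt for some effective $D'\sim_{\mathbb Q}D-H$;*
* *(c) the poles of $\sigma$, and the components of $\Gamma$ that are not Poisson, lie in $\mathbb B_+(D)$.*

*Then every prime divisor $E$ over $Z$ satisfies*
$$w(E)\leq A_{Z,\Gamma}(E)-\operatorname{ord}_E\|D\|+6\big(\operatorname{ord}_E\|D-H\|-\operatorname{ord}_E\|D\|\big).$$

We begin with a reduction. The hypotheses persist under crepant pullback, because exceptional divisors lie in the augmented base locus of a pullback. Subtract a small ample class from $D-H$, and resolve the base ideal of a large multiple. We may then assume that $E\subset Z$ and that $D\sim_{\mathbb Q}L+B$, where:

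* $L-H$ is ample, $B\geq0$, and $\operatorname{Supp}B=\mathbb B_+(D)$;
* $\Delta=\operatorname{Supp}\Gamma\cup\operatorname{Supp}B$ has simple normal crossings, and $(Z,\Gamma+B)$ is sub-klt;
* $\operatorname{ord}_EB$ is as close as we like to $\operatorname{ord}_E\|D-H\|$.

It then suffices to prove
$$w(E)\leq A_{Z,\Gamma+B}(E)+7\big(\operatorname{ord}_EB-\operatorname{ord}_E\|D\|\big).\tag{3.1}$$
If $E\not\subset\operatorname{Supp}B$, this is immediate from (c). So we assume $E\subset\operatorname{Supp}B$.

### 3.1. Fujita approximations

The next lemma is a version of the special Fujita approximations of Trusiani [Tr]; see also Boucksom's appendix there. We include a proof of the form we need.

**Lemma 3.2.** *There are log resolutions $p_k:Z_k\to Z$ of $(Z,\Delta)$, isomorphic outside $\operatorname{Supp}B$, and decompositions $p_k^*D\sim_{\mathbb Q}P_k+B_k$ with $P_k$ ample and $0\leq B_k\leq p_k^*B$, such that*
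$$\varepsilon_k:=\sum_{F\subset p_k^{-1}\Delta}\max\{w(F),0\}\,P_k^{d-1}\cdot F\longrightarrow0.$$

*Proof.* Fix $k_0$ large and divisible. For divisible $l$, the sheaf $\mathcal J(\|lD\|)\otimes\mathcal O(lD+k_0L)$ is globally generated [La, Corollary 11.2.13]. Together with subadditivity, this gives
$$\operatorname{ord}_F|kD|\leq k\operatorname{ord}_F\|D\|+k_0\operatorname{ord}_FB\tag{3.2}$$
for all divisors $F$ over $Z$ and all sufficiently divisible $k$.

Let $k$ run through large factorials, and let $kP_k$ and $kB_k$ be the free and fixed parts of $|kD|$ on a resolution. Since $\operatorname{Supp}B\subset\mathbb B_+(D)$, it follows from [BFJ, Theorems B and C] that
$$P_k^{d-1}\cdot p_k^*B\longrightarrow\langle D^{d-1}\rangle\cdot B=0.\tag{3.3}$$

Let $F\subset p_k^{-1}(\operatorname{Supp}B)$ satisfy $P_k^{d-1}\cdot F>0$. There are sections $s_0,\dots,s_{d-1}$ of $kD$, of minimal order along $F$, whose ratios $f_i=s_i/s_0$ are algebraically independent on $F$. Let $g$ be a local equation of $\operatorname{Supp}B$ on $Z$. Then
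$$d\log g\wedge df_1\wedge\dots\wedge df_{d-1}$$
has a simple pole along $F$. So its coefficient with respect to a local generator of $K_Z$ has order $-A_Z(F)$.

Embed $\Omega^1_Z$ as a subbundle of a sum of copies of $\mathcal O(k_0L)$. The components of $s_0\,ds_i-s_i\,ds_0$ become sections of $2kD+k_0L$. Adding $k_0B$ to their divisors shows that they have order at least $2k\operatorname{ord}_F\|D\|-k_0\operatorname{ord}_FB$. By (3.2), the coefficients of $df_i$ have order at least $-3k_0\operatorname{ord}_FB$.

It follows that $A_Z(F)\leq C\operatorname{ord}_FB$, with $C$ independent of $k$ and $F$. The poles of $\sigma$ lie in $\operatorname{Supp}B$, so Lemma 2.2(2) gives $w(F)\leq C'\operatorname{ord}_FB$. The components of $p_k^{-1}\Delta$ not lying over $\operatorname{Supp}B$ are Poisson. Hence (3.3) gives $\varepsilon_k\to0$.

Finally, for small $\epsilon>0$ the divisor $p_k^*(L+\epsilon B)$ becomes ample after subtracting a sufficiently small effective exceptional divisor. Replace $P_k$ by a convex combination with this ample divisor, giving the latter very small weight. This preserves all the required properties. ∎

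### 3.2. Proof of Theorem 3.1

We normalize $dd^c$ so that curvature forms represent first Chern classes. For an effective $\mathbb Q$-divisor $G$, we write $|s_G|\leq1$ for the norm of its canonical section in a smooth metric. The constants $C,C_0,c>0$ are independent of $k$.

*Step 1: the metrics.* Write $\Delta=\sum\Delta_j$ and $a_j=A_{Z,\Gamma+B}(\Delta_j)>0$. Choose a Kähler form $\omega_0\in c_1(L)$ dominating the curvature of a metric on $H$. Since $L\sim_{\mathbb Q}-(K_Z+\Gamma+B)$, there is a smooth volume form $dV$ such that
$$\nu=\prod_j|s_{\Delta_j}|^{2a_j-2}\,dV$$
has Ricci form $\omega_0$ on $Z\setminus\Delta$.

Fix a rational $\tau\in(0,1)$ with $(Z,\Gamma+(1+\tau)B)$ sub-klt. Fix $\beta\in(0,1)$ smaller than every $a_j-\tau\operatorname{ord}_{\Delta_j}B$. Let $\rho$ be a small positive multiple of $\sum|s_{\Delta_j}|^{2\beta}$. Then $\omega=\omega_0+dd^c\rho\geq\omega_0/2$ is a metric with cone angle $2\pi\beta$ along $\Delta$.

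For each $k$, we solve
$$\theta^d=e^{\tau u}\nu,\qquad\theta=\omega_0+dd^cu,\qquad u=h+\log|s_{B_k}|^2-\log|s_B|^2\tag{3.4}$$
on $Z\setminus\Delta$, with $h$ bounded. On $Z_k$ this is an equation in the Kähler class $c_1(P_k)$. Its right-hand side is $e^{\tau h}\prod|s_F|^{2b_F-2}$ times a smooth volume form, with rational $b_F>0$.

Pull the equation back to a Kawamata cover clearing the denominators of the $b_F$. The density becomes $e^{\tau h}$ times the squared norm of a holomorphic section. By [Ya, §7], there is a unique solution with bounded complex Hessian, and it is smooth where the density is positive. It descends to the unique bounded solution on $Z_k$.

The auxiliary branch divisors of the cover can be chosen to avoid any given point, and logarithmic vector fields lift away from them. Hence $\theta$ is smooth on $Z\setminus\Delta$, and local sections of $T_{Z_k}(-\log p_k^{-1}\Delta)$ have bounded $\theta$-length. This last bound depends on $k$.

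*Step 2: bounds on the potential.* Put $B'=B-\operatorname{ord}_E\|D\|\cdot E\geq0$. We claim that
$$-C\leq u\leq C-\log|s_{B'}|^2.\tag{3.5}$$

For small $\epsilon>0$, the function $u-\rho-\epsilon\log|s_\Delta|^2$ attains its minimum off $\Delta$. There $\theta\geq\omega/2$, so $e^{\tau u}\geq2^{-d}\omega^d/\nu\geq c$. Letting $\epsilon\to0$ gives the lower bound.

Since $\operatorname{ord}_EB_k\geq\operatorname{ord}_E\|D\|$, the function $\tilde u=u+\log|s_{B'}|^2$ is $C\omega_0$-psh on $Z$. Also $\int e^{\tau\tilde u}\nu\leq P_k^d\leq\operatorname{vol}(D)$. Compactness of normalized quasi-psh functions now bounds $\sup\tilde u$.

*Step 3: the Bochner inequality.* By (3.4), we have $\operatorname{Ric}\theta=(1+\tau)\omega_0-\tau\theta\leq2\omega_0$. Write $\square=\operatorname{tr}_\theta dd^c$. Where $\sigma\neq0$, the Bochner formula gives
$$\square\log|\sigma|^2_\theta\geq-3\operatorname{tr}_\theta\omega_0\geq-6\operatorname{tr}_\theta\omega.$$
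Therefore the function $f=\log|\sigma|^2_\theta-7(u-\rho)$ satisfies
$$\square f\geq\operatorname{tr}_\theta\omega-7d.$$

By (3.5) and the choice of $\beta$, we have $\theta^d/\omega^d\leq C|s_\Delta|^{c}$. So the set $\{\operatorname{tr}_\theta\omega\leq7d+1\}$ lies in a fixed compact subset of $Z\setminus\Delta$, and $\theta\leq C\omega$ on it. In particular, $f$ is uniformly bounded above on this set. We conclude that
$$\square f\geq1\quad\text{on }\{f>C_0\}.\tag{3.6}$$

*Step 4: the set where $f$ is large.* Choose numbers $q_F>\max\{w(F),0\}$ for the components $F$ of $p_k^{-1}\Delta$. For $\eta>0$, put
$$f_\eta=f+\sum_Fq_F\log\frac{|s_F|^2}{|s_F|^2+\eta}.$$
By Step 1 and (3.5), this function tends to $-\infty$ along $p_k^{-1}\Delta$.

Take a regular value $t\in(C_0,C_0+1)$. The set $U=\{f_\eta>t\}$ is relatively compact in $Z\setminus\Delta$, and Stokes' theorem gives $\int_U\square f_\eta\,\theta^d\leq0$. With (3.6), this yields
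$$\int_U\theta^d\leq d\sum_Fq_F\int_U\chi_{F,\eta}\wedge\theta^{d-1},\qquad\chi_{F,\eta}=\Theta_F+dd^c\log(|s_F|^2+\eta),$$
where $\Theta_F$ is the curvature form of $\mathcal O(F)$.

Now $\chi_{F,\eta}\geq\frac{\eta}{|s_F|^2+\eta}\Theta_F$, and $\int_{Z_k}\chi_{F,\eta}\wedge\theta^{d-1}=P_k^{d-1}\cdot F$. By dominated convergence, the integral over $U$ is at most $P_k^{d-1}\cdot F+o(1)$ as $\eta\to0$. (Such regularizations are standard in the Bochner technique on singular varieties; compare [Gu].)

Let $\eta\to0$, and then let $q_F$ decrease to $\max\{w(F),0\}$. Since $\theta^d\geq c\nu$, we obtain
$$\nu\{f>C_0+1\}\leq C\varepsilon_k\longrightarrow0.\tag{3.7}$$

*Step 5: integrability.* Simultaneous diagonalization of $\omega$ and $\theta$ gives
$$|\sigma|_\omega^2\,\theta^d\leq C|\sigma|^2_\theta\;\omega^2\wedge\theta^{d-2}.$$
On $\{f\leq C_0+1\}$ we have $|\sigma|^2_\theta\leq Ce^{7u}$. So on this set, (3.4) and (3.5) give
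$$|\sigma|^2_\omega\,|s_{B'}|^{14}\,\nu\leq C\,\omega^2\wedge\theta^{d-2}.$$
The total mass of $\omega^2\wedge\theta^{d-2}$ is $(p_k^*L)^2\cdot P_k^{d-2}\leq\operatorname{vol}(D)$. The left-hand side does not depend on $k$. By (3.7) and Fatou's lemma, it is integrable on $Z$.

Near a general point of $E=\{z=0\}$, we have $|\sigma|_\omega\geq c|z|^{\beta-w(E)}$. Integrability forces
$$\beta-w(E)+7\operatorname{ord}_EB'+A_{Z,\Gamma+B}(E)>0.$$
Since $\beta$ can be arbitrarily small, (3.1) follows. ∎

### 3.3. Filtrations of Poisson type

Let $(\mathscr X,\sigma)\to C$ be a family of Poisson Fano varieties over a smooth affine curve, with fibre $X$ over $0$. We shrink $C$ around $0$ freely. For sufficiently divisible $m$, put
$$\mathcal R_m=H^0(\mathscr X,-mK_{\mathscr X/C}),\qquad R_m=H^0(X,-mK_X).$$
Given finitely many Poisson divisors $E_i$ over $\mathscr X$, and rationals $b_i,c_i\geq0$, set
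$$\mathcal F^\lambda R_m=\operatorname{im}\big(\{s\in\mathcal R_m: b_i\operatorname{ord}_{E_i}s+mc_i\geq\lambda\text{ for all }i\}\to R_m\big).$$
We say that $\mathcal F$ is *of Poisson type* if it has this form and the number
$$\lambda_{\max}=\sup\{\lambda:\mathcal F^{m\lambda}R_m\neq0\text{ for some }m>0\}$$
is finite. For a single divisor $E$, with $b=1$ and $c=0$, we write $\mathcal F_E$. As usual, $S(\mathcal F)$ is the limit of $1/m$ times the average of the jumping numbers on $R_m$.

For $\lambda<\lambda_{\max}$, let $I^\lambda_m$ be the base ideal of $\mathcal F^{m\lambda}R_m$, and put
$$\phi_\lambda(v)=\lim_m\frac{v(I_m^\lambda)}m,\qquad h(\lambda)=\sup_v\frac{\phi_\lambda(v)}{A(v)}=\frac1{\operatorname{lct}(I^\lambda_\bullet)}.$$
Both functions are finite and convex in $\lambda$, and they vanish for $\lambda\leq0$. The *log canonical slope* of [XZ] is
$$\mu(\mathcal F)=\sup\{\lambda<\lambda_{\max}:h(\lambda)\leq1\}.$$

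For $\lambda<\mu(\mathcal F)$, convexity gives $h(\lambda)<1$. Let $\mathfrak b^\lambda_m$ be the base ideal on $\mathscr X$ of the submodule defining $\mathcal F^{m\lambda}R_m$. By inversion of adjunction,
$$(\mathscr X,X+\tfrac1m\mathfrak b^\lambda_m)\text{ is plt near }X\text{ for some }m.\tag{3.8}$$
In particular, $\mu(\mathcal F_E)\leq A_{\mathscr X,X}(E)$ whenever the centre of $E$ meets $X$.

**Proposition 3.3.** *Let $\mathcal F$ be of Poisson type, with $\mu=\mu(\mathcal F)<\lambda_{\max}$.*

1. *Every divisor $P$ over $X$ satisfies $w(P)\leq A(P)-\phi_\mu(P)$.*
2. *For each $\epsilon>0$, some divisorial lc place $P$ of a complement of $X$ satisfies $\phi_\mu(P)\geq(1-\epsilon)A(P)$.*

*Proof.* Fix a rational $\lambda\in(0,\lambda_{\max})$, and omit it from the notation for ideals. The defining conditions read $\operatorname{ord}_{E_i}s\geq m\lambda_i$, with distinct $E_i$ and rational $\lambda_i\geq0$. On a resolution $p:Z^\circ\to\mathscr X$ containing the $E_i$, put
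$$D=-p^*K_{\mathscr X}-\sum\lambda_iE_i.$$

There is a section of level $\lambda'>\lambda$ not vanishing on $X$. So $D$ is $\mathbb Q$-linearly equivalent to $-(1-\lambda/\lambda')p^*K_{\mathscr X}$ plus an effective divisor not containing the strict transform of $X$. Hence it is also equivalent to an ample divisor plus such an effective divisor. The proof of (3.2) then gives an effective Cartier divisor $G\not\supset X$ on $\mathscr X$ such that
$$v(\mathfrak b_m)\leq m\,v(\mathfrak b_\bullet)+v(G)\tag{3.9}$$
for all divisorial $v$ and all sufficiently divisible $m$. Here $v(\mathfrak b_\bullet)=\inf_m v(\mathfrak b_m)/m$.

(1) We may assume $\sigma\neq0$. Let $\lambda<\mu$, choose a rational $c\in(0,1)$, and define $\Gamma$ by
$$K_{Z^\circ}+\Gamma=p^*(K_{\mathscr X}+cX)+\sum\lambda_iE_i.$$
Compactify $Z^\circ\to C$ to $Z\to\overline C$, with $Z$ smooth and projective. Extend $D$ and $\Gamma$ so that $K_Z+\Gamma+D\sim_{\mathbb Q}0$. Let $H$ be a multiple of the sum of the fibres at infinity, so large that $\sigma$ vanishes along them as a section of $\wedge^2T_Z\otimes\mathcal O(H)$.

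For $j\gg0$, Theorem 3.1 applies to $D+jH$ and $\Gamma-jH$:

* Condition (a) holds because the sets $\mathbb B_+(D+jH)$ decrease, and so stabilize.
* Condition (b) holds over $C$ by (3.8). It holds at infinity because the coefficients of $\Gamma-jH$ there tend to $-\infty$, while the added multiples of $H$ move freely.
* For (c), the only divisors to consider are the $p$-exceptional ones other than the $E_i$. Adding such a divisor to $D+jH$ creates no new sections in any multiple. So it lies in $\mathbb B_+(D+jH)$, by [BFJ].

For $v$ centred over $C$, the numbers $v\|D+jH\|$ decrease to the asymptotic order of $D$ on $Z^\circ$. So the last term in Theorem 3.1 tends to zero as $j\to\infty$. Letting also $c\to1$, and using (3.9), we get
$$w(v)\leq A_{\mathscr X,X}(v)-v(\mathfrak b_\bullet)\leq A_{\mathscr X,X}(v)-\tfrac1mv(\mathfrak b_m)+\tfrac1mv(G).$$
Apply Lemma 2.2(3), and let $m\to\infty$. This gives $w(P)\leq A(P)-\phi_\lambda(P)$. Now let $\lambda\to\mu$.

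(2) Fix $\lambda_1\in(\mu,\lambda_{\max})$. For $\mu<\lambda<\lambda_1$, convexity gives
$$\phi_\lambda\leq\phi_\mu+\frac{\lambda-\mu}{\lambda_1-\mu}\,h(\lambda_1)A.$$
So we may choose a rational $\lambda>\mu$ with $\phi_\lambda\leq\phi_\mu+\frac\epsilon2A$.

Restricting (3.9) by means of Lemma 2.2(3) gives $\operatorname{ord}_PI_m\leq m\phi_\lambda(P)+\operatorname{ord}_P(G|_X)$. For large $m$, the last term is at most $\frac{m\epsilon}2A(P)$ for every $P$.

Let $P$ compute $\operatorname{lct}(I_m)$, which is less than $1/m$. Since $I_m$ is the base ideal of a subsystem of $|-mK_X|$, the divisor $P$ is an lc place of a complement. Also $\operatorname{ord}_PI_m\geq mA(P)$. Combining these inequalities proves (2). ∎

## 4. The valuative criterion

We now prove Theorem 2. The use of bounded complements follows [BLX].

**Lemma 4.1.** *Let $\mathscr X\to T$ be a family of Poisson Fano varieties over a variety. There are finitely many smooth varieties $T_j\to T$, each with a family of $N$-complements and a fibrewise log resolution, such that:*

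* *every $N$-complement of every fibre occurs in one of these families;*
* *the functions $A$, $S$ and $w$ on the cones of lc places are independent of the point of $T_j$.*

*Proof.* The $N$-complements of the fibres form a bounded family. Stratify its base and pass to étale covers, to obtain fibrewise log resolutions whose strata have irreducible fibres. Then $A$ is constant, and so is $S$, by (K2).

By Lemma 2.2(1), the function $w$ on a cone is determined by the Newton polyhedron of $\sigma$ along the corresponding stratum. The finitely many coefficients giving its vertices on the generic fibre remain nonzero over an open set. We conclude by Noetherian induction. ∎

**Proposition 4.2.** *Every filtration of Poisson type on $(X,\sigma)$ satisfies*
$$\mu(\mathcal F)\geq\bar\delta(X,\sigma)\,S(\mathcal F).$$
*If $\delta(X,\sigma)<1$, then it is the minimum of $A/S$ over the Poisson lc places of $N$-complements, with $N$ as in (K1).*

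*Proof.* Let $\delta'$ be the smaller of $1$ and the infimum of $A/S$ over these lc places. By Lemma 4.1 and (K2), the infimum is attained if $\delta'<1$. Rational points are dense in the Poisson part of each cone, so $\delta'\geq\bar\delta$.

We show that $\mu\geq\delta'S(\mathcal F)$. We may assume $\mu<S(\mathcal F)$. Then $0<\mu<\lambda_{\max}$. By Proposition 3.3 and (K1), there are lc places $v_j$ of $N$-complements with
$$A(v_j)=1,\qquad\phi_\mu(v_j)\to1,\qquad\limsup w(v_j)\leq0.$$

The convex function $\lambda\mapsto\phi_\lambda(v_j)$ vanishes at $0$. So it has a supporting line at $\mu$ of slope $\xi\geq\phi_\mu(v_j)/\mu$. Every $s\in\mathcal F^{m\lambda}R_m$ then satisfies $v_j(s)/m\geq\phi_\mu(v_j)+\xi(\lambda-\mu)$. Averaging over bases compatible with $\mathcal F$ gives
$$S(v_j)\geq\phi_\mu(v_j)+\xi\,(S(\mathcal F)-\mu)\geq\phi_\mu(v_j)\,S(\mathcal F)/\mu.$$

By Lemma 4.1, after passing to a subsequence, we may replace the $v_j$ by a convergent sequence in a single cone, with the same values of $A$, $S$ and $w$. Its limit is a Poisson lc place with $A/S\leq\mu/S(\mathcal F)$. This proves $\mu\geq\delta'S(\mathcal F)$.

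Finally, let $E$ be any Poisson divisor over $X$, and apply this to $E\times C$ in the trivial family. We get $A(E)\geq\delta'S(E)$. Hence $\delta'=\bar\delta$. ∎

The next lemma connects Poisson stability with the K-stability of pairs. The use of the ACC here is similar to that in [Zh].

**Lemma 4.3.** *For each $n$ and $l$ there is $c_0<1$ with the following property. Let $\Gamma$ be an $l$-complement of a Poisson Fano $n$-fold, all of whose special lc places are Poisson. Let $c\in(c_0,1)$ be rational.*

*If $\delta(X,c\Gamma)<1$, then $\delta(X,c\Gamma)=A(E)/S(E)$ for a special Poisson divisor $E$. In all cases, $\delta(X,c\Gamma)\geq\bar\delta(X,\sigma)$.*

*Proof.* Suppose that $\delta(X,c\Gamma)<1$. By (K3), it is computed by a special divisor $E$ of the pair. On the test configuration, $K+c\Gamma\sim_{\mathbb Q}(1-c)K$, so $E$ is also special for $X$.

The central fibre $(X_0,c\Gamma_0)$ is klt. By the ACC for log canonical thresholds [HMX], we can choose $c_0(n,l)$ so that this forces $(X_0,\Gamma_0)$ to be lc. By inversion of adjunction, the Calabi–Yau pair $(\mathscr X_E,X_0+\Gamma)$ is then lc.

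This pair is crepant to $(X\times\mathbb A^1,\Gamma\times\mathbb A^1+(1-a)X\times\{0\})$ for some $a\geq0$. The log discrepancy of $X_0$ is therefore $0=A_{X,\Gamma}(E)+a$. So $E$ is an lc place of $\Gamma$, and hence Poisson.

For an lc place of $\Gamma$, passing from $X$ to $(X,c\Gamma)$ multiplies both $A$ and $S$ by $1-c$. The lemma follows. ∎

**Corollary 4.4.** *If $\delta(X,\sigma)<1$, then it is computed by a special Poisson divisor.*

*Proof.* Take a minimizer $v$ as in Proposition 4.2. By Lemma 2.4, it is an lc place of a complement $\Gamma$ all of whose lc places are Poisson. Thus $\delta(X,c\Gamma)\leq\delta(X,\sigma)<1$, and Lemma 4.3 applies. ∎

*Proof of Theorem 2.* Clearly (1) implies (2). Corollary 4.4 shows that (2) implies (3), and proves the last assertion.

Assume (3), and let $(\mathscr X,\mathscr L)$ be a normal Poisson test configuration. Its filtration has the form
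$$\mathcal F^\lambda R_m=\{s:v_i(s)+mc_i\geq\lambda\text{ for all }i\},$$
where the $v_i$ are induced by the components of the central fibre [BHJ, §5]. After a shift, it is of Poisson type, by Lemma 2.3. Its Ding invariant is $\mu(\mathcal F)-S(\mathcal F)$ [BLXZ, §3], and $\mathrm{DF}\geq\mathrm{Ding}$ [Be, Fu]. Proposition 4.2 now gives (1).

Suppose that $\mathrm{DF}=0$. Then $\mathrm{DF}=\mathrm{Ding}$, so $(\mathscr X,\mathscr X_0)$ is lc and $\mathscr L\sim_{\mathbb Q}-K_{\mathscr X}$ over $\mathbb A^1$ [Be, Fu]. By [LX], after a base change there is a special test configuration $\mathscr X^s$ whose central fibre is an lc place of this pair. Moreover $\mathrm{DF}(\mathscr X^s)\leq0$, with equality only if $\mathscr X$ is special. By Lemma 2.2(2), $\mathscr X^s$ is Poisson, so equality holds. ∎

**Example 4.5.** Let $X$ be a smooth threefold with $-K_X=2L$ and $L$ very ample. A Lefschetz pencil $\langle q,q'\rangle$ in $|L|$ defines a Poisson structure
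$$\sigma=q\,dq'-q'dq\in H^0(\Omega^1_X(2L))=H^0(\wedge^2T_X).$$
On $\mathbb P^3$ these are the Sklyanin structures.

Given a divisor $E$ over $X$, choose the basis so that $q/q'$ is either nonconstant or zero on $E$. Then $d\log(q'/q)$ has logarithmic order zero along $E$. So $w(E)=A_{X,Q+Q'}(E)$, where $Q,Q'$ are the two members of the pencil.

The pair $(X,Q+Q')$ is dlt. Thus the Poisson divisors are monomial in $(q,q')$, with some weights $(a,b)$. Since $q,q'$ is a regular sequence in the section ring of $L$, with quotient a domain, we get $A=a+b$ and $S=(a+b)/2$. Hence $\delta(X,\sigma)=2$, and $(X,\sigma)$ is Poisson K-polystable.

This applies to the blow-up of $\mathbb P^3$ at a point. That threefold is K-unstable, since its exceptional divisor has $A=1$ and $S=17/14$.

## 5. Openness and boundedness

### 5.1. Openness

**Proposition 5.1.** *In a family of Poisson Fano varieties, the function $\bar\delta$ is constructible and lower semicontinuous.*

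*Proof.* Constructibility follows from Lemma 4.1 and Proposition 4.2. It remains to consider a family over a smooth curve whose general fibre has $\bar\delta=\delta<1$, and to show that $\bar\delta(X_0,\sigma_0)\leq\delta$.

After a finite base change, Lemma 4.1 gives horizontal Poisson divisors $E$ for which $A/S$, on the generic fibre, is arbitrarily close to $\delta$. The submodules $\{\operatorname{ord}_E\geq\lambda\}$ of $\mathcal R_m$ are saturated. So $S(\mathcal F_E)$ equals the value $S(E)$ on the generic fibre. By Proposition 4.2,
$$A(E)\geq\mu(\mathcal F_E)\geq\bar\delta(X_0,\sigma_0)\,S(E).\qquad∎$$

The geometric fibre over a nonclosed point is abstractly isomorphic to a very general fibre over its closure. So the proposition covers these fibres too.

### 5.2. An effective Iitaka fibration

The following is a consequence of three theorems of Birkar.

**Lemma 5.2.** *Given $n$ and $\epsilon>0$, there is an integer $m$ with the following property. Let $Y$ be a $\mathbb Q$-factorial $\epsilon$-lc projective variety of Fano type, of dimension at most $n$. Let $M$ be a nef integral Weil divisor. Then the ratios of sections of any positive multiple of $mM$ generate the function field of the ample model of $M$.*

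*Proof.* If $M$ is big, then $M-K_Y$ is pseudoeffective, and this is the effective birationality theorem [Bi3, Theorem 1.1].

Otherwise, run a $K_Y$-MMP over the ample model. This preserves the hypotheses and the sections of multiples of $M$. So we may assume that there is a Mori fibre space $g:Y\to Y'$ over the ample model. The base $Y'$ is $\mathbb Q$-factorial and of Fano type. By [Bi4, Theorem 1.1], it is $\epsilon'$-lc, and the fibres of $g$ over codimension one points have bounded multiplicities. Both bounds depend only on $n$ and $\epsilon$.

On the geometric generic fibre, $M$ is torsion, say of order $q$. That fibre and the associated cyclic cover are $\epsilon$-lc Fano varieties whose volumes have ratio $q$. Such varieties are bounded [Bi2], so $q$ is bounded.

It follows that $qM\sim g^*M'$ for a nef $\mathbb Q$-divisor $M'$. Its denominators are bounded, by the bound on multiplicities. We conclude by induction on the dimension. ∎

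### 5.3. General complements

**Proposition 5.3.** *There is $l=l(n)$ with the following property. Let $(X,\sigma)$ be a Poisson Fano $n$-fold, and let $l\Gamma\in|-lK_X|$ be general. Then $\Gamma$ is a complement, and its special lc places are Poisson.*

*Proof.* Take $N$ from (K1), take $m$ from Lemma 5.2 with $\epsilon=1/N$, and put $l=mN$. Let $\Delta$ be an $N$-complement. By Bertini's theorem, $\Gamma$ is a complement, and each divisorial lc place $G$ of $\Gamma$ satisfies
$$\operatorname{ord}_G(s)\geq lA(G)\quad\text{for all }s\in H^0(X,-lK_X).\tag{5.1}$$
In particular, $G$ is an lc place of $\Delta$.

Suppose that $G$ is special and that $k=w(G)>0$. The central fibre $X_0$ of $\mathscr X_G$ is birational to $G\times\mathbb C^*$. The coordinate on the second factor is $\zeta=z/t$, where $z$ is a local equation of $G$. Let $v_+$ and $v_-$ be the orders along $\zeta=0$ and $\zeta=\infty$.

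The bivector $t^k\sigma$ restricts to a nonzero Poisson structure $\sigma_0$ on $X_0$, equal to $\zeta^{-k}$ times an invariant rational bivector. Hence
$$w_{\sigma_0}(v_+)=k,\qquad w_{\sigma_0}(v_-)=-k.$$

The initial form of $s\in H^0(X,-jK_X)$ has $\zeta$-degree $\operatorname{ord}_Gs-jA(G)$. Initial forms span $H^0(X_0,-jK_{X_0})$, by Kawamata–Viehweg vanishing. A section $s_0$ of degree $i$ in this space satisfies
$$v_\pm(s_0)=jA(v_\pm)\pm i.$$

Since $G$ is an lc place of $\Delta$, the limit $\Delta_0$ is an $N$-complement of $X_0$, cut out by a section of degree zero. Both $v_+$ and $v_-$ are lc places of $\Delta_0$.

Apply Lemma 2.4 to $(X_0,\sigma_0,\Delta_0)$. We have $v_-\in\Sigma$ and $v_+\notin\Sigma$. The connected group $\mathbb C^*$ fixes the lc places of $\Delta_0$, so it acts on each space $H^0(Y,jM)$. Because $v_-\in\Sigma$, all degrees occurring there are nonpositive. By (5.1), all degrees occurring in $H^0(Y,lM)$ are therefore zero.

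By Lemma 5.2, $\mathbb C^*$ then acts trivially on the function field of the ample model of $M$. So every section of every multiple of $lM$ has degree zero. This makes $v_+$ an lc place of the complement in Lemma 2.4(2), contradicting $v_+\notin\Sigma$. ∎

*Proof of Theorem 3.* Take $\Gamma$ from Proposition 5.3, and take $c=c(n)$ as in Lemma 4.3. Since $A_X\geq A_{X,c\Gamma}$ and $S_{X,c\Gamma}=(1-c)S_X$, we have
$$\delta(X)\geq(1-c)\,\delta(X,c\Gamma)\geq(1-c)\,\bar\delta(X,\sigma).\qquad∎$$

**Corollary 5.4.** *For each $\delta_0>0$, the Poisson Fano varieties of dimension $n$ and volume $V$ with $\bar\delta\geq\delta_0$ form an open substack of finite type.*

*Proof.* Openness is Proposition 5.1. Fano $n$-folds with volume and $\delta$-invariant bounded below form a bounded family [Ji, BJ], so Theorem 3 gives boundedness. ∎

## 6. Construction of the moduli space

In this section we prove Theorem 1. The families we consider are over the germ of a smooth curve $(C,0)$, with coordinate $t$.

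### 6.1. Comparing two models

Let $\mathscr X$ and $\mathscr X'$ be families of Poisson Fano varieties, identified over $C\setminus0$. We call each a *model* of the other. Choose a basis $(s_i)$ of $\mathcal R_m$ such that $(t^{-e_i}s_i)$ is a basis of $\mathcal R'_m$, and put
$$a(\mathscr X,\mathscr X')=A_{\mathscr X,X_0}(X_0'),\qquad e(\mathscr X,\mathscr X')=\lim_m\frac{\sum_i e_i}{m\operatorname{rk}\mathcal R_m}.$$

As in [BX], the jumping numbers of the filtration $\mathcal F_{X_0'}$ on $R_m$ are $e_i+ma$. The smallest is zero, since $-mK_{\mathscr X/C}$ is globally generated. Thus $ma=-\min e_i$, and $a$ satisfies the triangle inequality. The invariant $e$ is additive. Both invariants are multiplied by the ramification index under base change.

The divisor $X_0'$ is Poisson, so Proposition 4.2 gives
$$a\ \geq\ \mu(\mathcal F_{X'_0})\ \geq\ \bar\delta(X_0,\sigma_0)\,(a+e).\tag{6.1}$$
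When $\mathscr X$ is trivial and $\mathscr X'=\mathscr X_E$, we have $a=A(E)$ and $e=S(E)-A(E)$.

Every finite type open substack of Poisson Fano varieties with fixed Hilbert polynomial has the form $[U/G]$. Here $U$ parametrizes its members with a basis of $H^0(-rK)$, for a sufficiently divisible $r$, and $G$ is the general linear group. The scheme $U$ has an ample linearized line bundle.

The leading term of the Knudsen–Mumford expansion gives a linearized $\mathbb Q$-line bundle $\Lambda$ on $U$, proportional to the CM line bundle. We normalize it so that $e(\mathscr X,\mathscr X')$ is the order at $0$ of the identification between the two pullbacks of $\Lambda$.

**Lemma 6.1.** *Let $E$ be a special Poisson divisor over $X_0$. After a ramified base change, $\mathscr X$ has a model $\mathscr X'$ with the same central fibre as $\mathscr X_E$, such that*
$$a(\mathscr X,\mathscr X')=A(E),\qquad e(\mathscr X,\mathscr X')=S(E)-A(E).$$

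*Proof.* Choose $[U/G]$ containing both central fibres, and lift $\mathscr X$ to an arc $z:C\to U$. The test configuration is given by a one-parameter subgroup $\rho$ for which $\rho(s)z(0)$ has a limit $z_E\in U$ as $s\to0$.

Take a $\rho$-invariant affine neighbourhood of $z_E$, with homogeneous coordinate functions. Those of negative degree vanish at $z(0)$. So for $k\gg0$, the arc $\rho(s)z(s^k)$ also tends to $z_E$. It defines $\mathscr X'$.

The number $a$ is determined by the weights of $\rho$ on $H^0(-rK)$. Trivializing $\Lambda$ near $z_E$ by a semi-invariant section shows that $e$ is determined by the weight of $\rho$ on $\Lambda_{z_E}$. So both numbers are the same as for $\mathscr X_E$. ∎

The next lemma is the Poisson analogue of results in [LWX, BLZ].

**Lemma 6.2.** *Let $E$ be a special Poisson divisor with $A(E)/S(E)=\bar\delta(X,\sigma)$. Then the central fibre $(X_0,\sigma_0)$ of $\mathscr X_E$ satisfies $\bar\delta(X_0,\sigma_0)=\bar\delta(X,\sigma)$.*

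*Proof.* Write $\delta=\bar\delta(X,\sigma)$. The quantity $b=(1-\delta)a-\delta e$ satisfies the triangle inequality. Let $\mathscr T$ be the trivial family. By hypothesis, $b(\mathscr T,\mathscr X_E)=0$.

Suppose that $\bar\delta(X_0,\sigma_0)<\delta$. By Corollary 4.4 and Lemma 6.1, after a base change there is a model $\mathscr X'$ with $b(\mathscr X_E,\mathscr X')<0$. Then $b(\mathscr T,\mathscr X')<0$, contradicting (6.1). The opposite inequality is Proposition 5.1. ∎

### 6.2. S-completeness and Θ-reductivity

Let $R$ be a DVR with uniformizer $\pi$. Recall the stacks
$$\overline{\mathrm{ST}}_R=[\operatorname{Spec}(R[x,y]/(xy-\pi))/\mathbb G_m],\qquad\Theta_R=[\mathbb A^1_R/\mathbb G_m].$$
A stack is *S-complete*, respectively *$\Theta$-reductive*, if maps to it extend uniquely across the closed point of the first, respectively the second.

**Proposition 6.3.** *The stack $\mathcal M_{n,V}$ satisfies both criteria for DVRs essentially of finite type over $\mathbb C$.*

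*Proof.* An extension, if it exists, is the Proj of the pushforward of the anticanonical algebra [ABHX, §2]. So it is unique, and its existence can be checked after a faithfully flat extension of $R$. Now $R$ is a local ring of a smooth curve over a finitely generated extension of $\mathbb C$, whose algebraic closure is isomorphic to $\mathbb C$. We may therefore work over a complex curve germ.

*Step 1: a divisor attaining the log canonical slope.* For S-completeness, we are given two models $\mathscr X,\mathscr X'$ with Poisson K-semistable fibres, which we may assume distinct. Put $E=X_0'$. Applying (6.1) in both directions gives $e=0$.

For $\Theta$-reductivity, we are given $\mathscr X$ and a special Poisson test configuration of its generic fibre, which we may assume nontrivial. It is induced by a horizontal Poisson divisor $E$. Its central fibre is Poisson K-semistable, so $A(E)=S(E)=S(\mathcal F_E)$.

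In both cases, Proposition 4.2 gives $\mu(\mathcal F_E)=A_{\mathscr X,X_0}(E)$.

*Step 2: a complement.* By (3.8), there are complements containing $X_0$ for which $E$ has arbitrarily small log discrepancy. So we can realize $E$ as a divisor on a $\mathbb Q$-factorial model $Y$ of Fano type over $C$, extracting nothing else. For every small $\epsilon>0$, the boundary $X_0+(1-\epsilon)E$ is contained in a complement on $Y$.

Along a sequence $\epsilon\to0$, the divisors $-(K_Y+X_0+(1-\epsilon)E)$ have a common minimal model. On that model, $X_0+E$ is an lc boundary and $-(K+X_0+E)$ is semiample, by passage to the limit. A general member gives a complement of $\mathscr X$ that contains $X_0$ and has $E$ as an lc place.

By Lemma 2.4, we can replace it by a complement $X_0+\Gamma$ whose lc places are all Poisson and still include $E$.

*Step 3: reduction to pairs.* By Lemma 2.2(3), the lc places of $(X_0,\Gamma|_{X_0})$ are Poisson. By Lemma 4.3 and the openness of K-semistability, $(\mathscr X,c\Gamma)$ is a family of K-semistable pairs for rational $c$ close to $1$.

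In the first case, $(\mathscr X',X_0'+\Gamma)$ is crepant to $(\mathscr X,X_0+\Gamma)$, so the same holds for $(\mathscr X',c\Gamma)$. In the second case, the given test configuration has $\mathrm{DF}=0$ for the pair, so (K4) applies to it.

In either case, (K5) extends the family of pairs across the closed point. On the total space $K+c\Gamma\sim_{\mathbb Q}(1-c)K$, so this is a family of Fano varieties. The bracket extends, because the total space is normal and the new fibre has codimension two.

*Step 4: the new fibre.* It is the central fibre of a special Poisson test configuration of $X_0$. We claim that $\mathrm{DF}=0$. In the first case, the test configurations of $X_0$ and $X_0'$ have opposite invariants, and both are nonnegative. In the second case, the invariant is constant over $C$. By Lemma 6.2, the new fibre is Poisson K-semistable. ∎

### 6.3. Semistable reduction

**Proposition 6.4.** *Suppose that the general fibre of $\mathscr X\to C$ is Poisson K-semistable. Then, after a finite base change, $\mathscr X$ has a model with Poisson K-semistable central fibre.*

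*Proof.* By Corollary 5.4, the locus $\bar\delta\geq\bar\delta(X_0,\sigma_0)$, with the given Hilbert polynomial, is a finite type stack $[U/G]$. Lift $\mathscr X$ to $z:C\to U$, and choose a projective compactification $\overline G$ of $G$.

Take the closure in $\overline G\times C\times U$ of the graph of $(g,t)\mapsto g\cdot z(t)$. Let $W$ be a resolution of this closure that is an isomorphism over $G\times C$. The models of $\mathscr X$ over finite covers of $C$, with fibres in $[U/G]$, are given by the curve germs $\gamma$ in $W$ that are centred on the fibre $W_0$, meet $G\times C$, and dominate $C$.

The pullbacks to $W$ of $\Lambda$ and of $z^*\Lambda$ are identified over $G\times C$. Their difference is a $\mathbb Q$-divisor $D$ supported on the boundary, and the model given by $\gamma$ has $e=\operatorname{ord}_0\gamma^*D$.

Consider a horizontal component of $D$. A transversal germ inside a general fibre $W_t$ gives a model of the trivial family with fibre $X_t$. Since $X_t$ is Poisson K-semistable, (6.1) gives $e\leq0$. So the horizontal coefficients of $D$ are nonpositive.

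Let $\tau$ be the largest ratio $\operatorname{coeff}_F(D)/\operatorname{coeff}_F(W_0)$ over the components $F$ of $W_0$. Then $D\leq\tau W_0$ near $W_0$. Hence every model as above, over a cover of ramification index $k$, has $e\leq k\tau$. Equality holds for a general germ transversal to a component attaining $\tau$.

Suppose that the central fibre of this last model is not Poisson K-semistable. Take a special Poisson divisor computing its $\delta$, and apply Lemma 6.1. The resulting model has fibres in $[U/G]$, by Lemma 6.2. It also has a strictly larger value of $e/k$, which is a contradiction. ∎

### 6.4. Proof of Theorem 1

Part (1) follows from Theorem 2 and Corollary 5.4. Part (3) is Proposition 6.4.

In characteristic zero, a finite type stack with affine diagonal has a separated good moduli space if it is S-complete and $\Theta$-reductive. It suffices to check this for DVRs essentially of finite type ([AHH, Theorem A]; see also [ABHX, §2.1]). So Proposition 6.3 gives $M_{n,V}$.

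Its closed points correspond to the closed points of the stack. Every $\mathbb C$-point of the stack specializes to a unique closed point, and the specialization is realized by a map from $[\mathbb A^1/\mathbb G_m]$ [AHH]. By §2.3, Theorem 2 and Lemma 6.2, such maps are exactly the normal Poisson test configurations with $\mathrm{DF}=0$. So a point is closed if and only if it is Poisson K-polystable. This proves (2). It also proves Corollary 1, since closed points of a stack with a good moduli space have reductive stabilizers.

For (4), apply Proposition 6.4 to the family $(X,\lambda\sigma)$ over $\mathbb A^1$. This gives the limit as $\lambda\to0$.

Finally, take a map from a punctured curve germ to the fixed locus. After a finite base change it lifts to $\mathcal M_{n,V}$, and the underlying family of Fano varieties extends over the puncture [LX, Theorem 1]. For $k\gg0$, the bivector $t^k\sigma$ is regular on this extension. Rescaling does not change the map to $M_{n,V}$, because its image lies in the fixed locus. By Proposition 6.4, the map extends after a further base change. The fixed locus is closed in a separated space of finite type, so it is proper. ∎

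## References

[ABHX] J. Alper, H. Blum, D. Halpern-Leistner, C. Xu, *Reductivity of the automorphism group of K-polystable Fano varieties*, Invent. Math. 222 (2020).

[ADL] K. Ascher, K. DeVleming, Y. Liu, *Wall crossing for K-moduli spaces of plane curves*, Proc. Lond. Math. Soc. 128 (2024).

[AHH] J. Alper, D. Halpern-Leistner, J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. 234 (2023).

[APS] V. Apostolov, B. Pym, J. Streets, *Poisson K-stability and the semiclassical Yau–Tian–Donaldson correspondence*, arXiv:2607.06688.

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[Be] R. Berman, *K-polystability of Q-Fano varieties admitting Kähler–Einstein metrics*, Invent. Math. 203 (2016).

[BFJ] S. Boucksom, C. Favre, M. Jonsson, *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. 18 (2009).

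[BHJ] S. Boucksom, T. Hisamoto, M. Jonsson, *Uniform K-stability, Duistermaat–Heckman measures and singularities of pairs*, Ann. Inst. Fourier 67 (2017).

[Bi1] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).

[Bi2] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

[Bi3] C. Birkar, *Geometry of polarised varieties*, Publ. Math. IHÉS 137 (2023).

[Bi4] C. Birkar, *Singularities on Fano fibrations and beyond*, arXiv:2305.18770.

[BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).

[BLX] H. Blum, Y. Liu, C. Xu, *Openness of K-semistability for Fano varieties*, Duke Math. J. 171 (2022).

[BLXZ] H. Blum, Y. Liu, C. Xu, Z. Zhuang, *The existence of the Kähler–Ricci soliton degeneration*, Forum Math. Pi 11 (2023).

[BLZ] H. Blum, Y. Liu, C. Zhou, *Optimal destabilization of K-unstable Fano varieties via stability thresholds*, Geom. Topol. 26 (2022).

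[BX] H. Blum, C. Xu, *Uniqueness of K-polystable degenerations of Fano varieties*, Ann. of Math. 190 (2019).

[Fu] K. Fujita, *A valuative criterion for uniform K-stability of Q-Fano varieties*, J. Reine Angew. Math. 751 (2019).

[GKKP] D. Greb, S. Kebekus, S. Kovács, T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS 114 (2011).

[Gu] H. Guenancia, *Semistability of the tangent sheaf of singular varieties*, Algebr. Geom. 3 (2016).

[HMX] C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).

[Ji] C. Jiang, *Boundedness of Q-Fano varieties with degrees and alpha-invariants bounded from below*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[La] R. Lazarsfeld, *Positivity in algebraic geometry II*, Springer, 2004.

[Lan] S. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).

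[Li] C. Li, *K-semistability is equivariant volume minimization*, Duke Math. J. 166 (2017).

[LMPZ] S. Lapointe, M. Matviichuk, B. Pym, B. Zupancic, *Weighted blowups and 3d Poisson desingularizations*, arXiv:2604.16698.

[LWX] C. Li, X. Wang, C. Xu, *Algebraicity of the metric tangent cones and equivariant K-stability*, J. Amer. Math. Soc. 34 (2021).

[LX] C. Li, C. Xu, *Special test configuration and K-stability of Fano varieties*, Ann. of Math. 180 (2014).

[LXZ] Y. Liu, C. Xu, Z. Zhuang, *Finite generation for valuations computing stability thresholds and applications to K-stability*, Ann. of Math. 196 (2022).

[Pa1] T. S. Papazachariou, *K-stability of adjoint foliated structures*, arXiv:2605.21995.

[Pa2] T. S. Papazachariou, *Θ-reductivity and S-completeness for adjoint Fano foliated structures*, arXiv:2607.17878.

[Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHÉS 80 (1994).

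[Tr] A. Trusiani, *A solution to the Yau–Tian–Donaldson conjecture through special Fujita approximations*, with an appendix by S. Boucksom, arXiv:2605.30063.

[Xu] C. Xu, *A minimizing valuation is quasi-monomial*, Ann. of Math. 191 (2020).

[XZ] C. Xu, Z. Zhuang, *On positivity of the CM line bundle on K-moduli spaces*, Ann. of Math. 192 (2020).

[Ya] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I*, Comm. Pure Appl. Math. 31 (1978).

[Zh] C. Zhou, *On wall-crossing for K-stability*, Adv. Math. 413 (2023).
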